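# Planar Coulomb gas on a system of Jordan arcs and curves at any temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Coulomb gas at inverse temperature $\beta>0$ on a finite disjoint union $E$ of Jordan arcs and Jordan curves of class $C^{2+\alpha}$. If $E$ has $p$ mutually exterior components, $q$ of which are arcs, we prove that the normalized partition function satisfies
$$\log\frac{\bar Z_n^\beta(E)}{\bar Z_n^\beta(\mathbb T)^{p-q}\,\bar Z_n^\beta(I)^q}=\frac1{24}J^A(E)+\frac18\Big(\sqrt{\tfrac\beta2}-\sqrt{\tfrac2\beta}\Big)^2J^F(E)+\log\Theta_\beta(x_n)+o(1).$$
Here $\mathbb T$ is a circle and $I$ is an interval. The energy $J^A$ combines the Loewner energies of the components with a Möbius invariant interaction determinant, $J^F$ is a Fekete energy, and $\Theta_\beta$ is a theta function evaluated at a point that moves linearly with $n$. We also find the fluctuations of linear statistics, and the asymptotics of the discriminant of $E$, which is the case $\beta=\infty$.

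We then allow components that lie inside closed curves. They are asymptotically empty if $\beta>2$, and hold a bounded number of particles if $\beta=2$. If $\beta<2$, the number of particles behind $\ell$ closed curves grows like the $\ell$-fold iterated logarithm of $n$. In each case the free energy is expanded up to $o(1)$.

## 1. Introduction

Let $E=\gamma_1\cup\dots\cup\gamma_p$ be a union of pairwise disjoint Jordan arcs and Jordan curves. We fix $\alpha\in(0,1)$ and assume that each component has an arc-length parametrization of class $C^{2+\alpha}$, up to the endpoints in the case of an arc. For a real function $u$ on $E$, put
$$Z_n^\beta(E)[e^u]=\frac1{n!}\int_{E^n}\prod_{a<b}|z_a-z_b|^\beta\prod_{a=1}^ne^{u(z_a)}|dz_a|. \tag{1.1}$$
For $u=0$ this is the partition function $Z_n^\beta(E)$ of the Coulomb gas on $E$. We denote expectation for the gas by $\mathbb E_n$. The *filling* of a configuration is $N=(N_1,\dots,N_p)$, where $N_j$ is the number of particles on $\gamma_j$.

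The free energy $\log Z_n^\beta$ is known up to $o(1)$ for one smooth closed curve [J22, CJ] and, by the work of Courteaut, Johansson and Viklund [CJV], for one analytic arc. Our goal is to determine it for every $E$ as above, and to express the constant term through the geometry of $E$.

### 1.1 Main results

#### Set-up and first statement

We call $E$ an *exterior system* if no component lies inside a closed curve of $E$. These sets, with this smoothness, are the setting of Widom's theory of extremal polynomials [W69].

For a signed measure $\sigma$, write $U^\sigma(z)=-\int\log|z-w|\,d\sigma(w)$ and $\mathcal I[\sigma]=\int U^\sigma d\sigma$. For functions on $E$, write
$$\mathcal D(f,g)=\frac1\pi\int_{\mathbb C\smallsetminus E}\nabla f\cdot\nabla g\,d^2z,\qquad \mathcal D(f)=\mathcal D(f,f),$$
where $f$ and $g$ are replaced by their bounded harmonic extensions.

Let $E$ be an exterior system with equilibrium measure $\nu=\rho|dz|$. Put $\omega_j=\nu(\gamma_j)$ and $H=-\int\log\rho\,d\nu$. Let $q_j=1$ if $\gamma_j$ is an arc and $q_j=0$ otherwise, and let $q=\sum q_j$. At each of the $2q$ endpoints $a$, put $c_a=\lim_{z\to a}\rho(z)|z-a|^{1/2}$. We normalize by
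$$\bar Z_n^\beta(E)=\frac{Z_n^\beta(E)}{\operatorname{cap}(E)^{\beta n^2/2}\,e^{(1-\beta/2)nH}\,(b_\beta n^{\beta/2-1})^n},\qquad b_\beta=\frac{(\pi\beta)^{\beta/2}e^{1-\beta/2}}{\Gamma(1+\beta/2)}. \tag{1.2}$$
This quantity is invariant under similarities. The reference sets are the unit circle $\mathbb T$ and $I=[-2,2]$. Three geometric objects enter the result.

*Loewner energies.* Let $f$ and $g$ be conformal maps from $\mathbb D$ and $\mathbb D^*=\{|z|>1\}$ onto the two sides of a Jordan curve $\eta$, with $g(\infty)=\infty$. The Loewner energy of $\eta$ [Wan] is
$$I^L(\eta)=\frac1\pi\int_{\mathbb D}\Big|\frac{f''}{f'}\Big|^2d^2z+\frac1\pi\int_{\mathbb D^*}\Big|\frac{g''}{g'}\Big|^2d^2z+4\log\Big|\frac{f'(0)}{g'(\infty)}\Big|.$$
If $\gamma_j$ is an arc with endpoints $a_j^\pm$, its *opened curve* $\eta_j$ is its preimage under
$$\mathcal J_j(w)=\tfrac12(a_j^++a_j^-)+\tfrac14(a_j^+-a_j^-)(w+1/w).$$

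*The interaction determinant.* Let $\mathcal H_j$ be the completion, in the norm $\mathcal I^{1/2}$, of the measures on $\gamma_j$ with mass zero and bounded density with respect to $\nu$. Let $G$ be the operator on $\bigoplus\mathcal H_j$ with quadratic form $\mathcal I[\sigma_1+\dots+\sigma_p]$. Its diagonal blocks are identities, and its other blocks are balayage operators. We shall see that $G$ is strictly positive and $G-1$ is trace class. The number $\det G\in(0,1]$ is Möbius invariant, since the energy of a measure of mass zero is.

*The theta function.* Let $h_j$ be the indicator function of $\gamma_j$, and let $P=(\frac12\mathcal D(h_i,h_j))_{i,j<p}$ be the period matrix. For $k\in\mathbb R^p$ with $\sum k_j=0$, put $A(k)=\sum_{i,j<p}(P^{-1})_{ij}k_ik_j$. For $x\in\mathbb R^p$ with $\sum x_j\in\mathbb Z$, put
$$\Theta_\beta(x)=\sum_{N\in\mathbb Z^p,\ \sum N_j=\sum x_j}e^{-\frac\beta2A(N-x)}.$$
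This function is $\mathbb Z^p$-periodic, and it is bounded above and away from zero.

Define
$$J^A(E)=\sum_{\text{curves}}I^L(\gamma_j)+\sum_{\text{arcs}}\Big(\frac12I^L(\eta_j)-3\log\big(\pi^2|a_j^+-a_j^-|\,c_{a_j^+}c_{a_j^-}\big)\Big)-12\log\det G. \tag{1.3}$$

**Theorem 1.1.** *Let $\beta=2$ and let $E$ be an exterior system. Then, as $n\to\infty$,*
$$Z_n^2(E)=(2\pi)^n\operatorname{cap}(E)^{n^2}\big(2^{1/12}e^{3\zeta'(-1)}n^{-1/4}\big)^q\,e^{J^A(E)/24}\,\big(\Theta_2(n\omega)+o(1)\big).$$

#### Statement for general $\beta$ and linear statistics

Put $Q^2=(\sqrt{\beta/2}-\sqrt{2/\beta})^2$ and $\vartheta=\frac12-\frac1\beta$. Sums over $a$ run over the endpoints. The function
$$v(z)=\log\rho(z)+\frac12\sum_a\log|z-a|$$
is continuous on $E$. We define the *Fekete energy* of $E$ by
$$J^F(E)=\mathcal D(v)+\sum_a\log(4\pi c_a^3)+\frac12\sum_{a\ne a'}\log|a-a'|+4qH-2q^2\log\operatorname{cap}(E), \tag{1.4}$$
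and we put
$$s_j=q_j-q\omega_j+\tfrac12\mathcal D(h_j,v),\qquad x_n=n\omega+\vartheta s.$$

**Theorem 1.2.** *Let $\beta>0$ and let $E$ be an exterior system. Then*
$$\log\frac{\bar Z_n^\beta(E)}{\bar Z_n^\beta(\mathbb T)^{p-q}\,\bar Z_n^\beta(I)^q}=\frac1{24}J^A(E)+\frac{Q^2}8J^F(E)+\log\Theta_\beta(x_n)+o(1).$$

The two reference partition functions are explicit; see Section 2.3. For real $u\in C^{1+\alpha}(E)$, set
$$M[u]=\mathcal D(v,u)+\sum_au(a)-2q\int u\,d\nu,\qquad (y_u)_j=\frac1{2\beta}\mathcal D(h_j,u).$$

**Theorem 1.3.** *Let $\beta>0$, let $E$ be an exterior system and let $u\in C^{1+\alpha}(E)$ be real. Then*
$$\mathbb E_n\Big[e^{\sum_b u(z_b)-n\int u\,d\nu}\Big]=\exp\Big(\frac{\mathcal D(u)}{4\beta}+\frac\vartheta2M[u]\Big)\frac{\Theta_\beta(x_n+y_u)}{\Theta_\beta(x_n)}+o(1).$$
*If the expectation is restricted to the configurations with filling $N$, the same holds, uniformly in $N$, with $\Theta_\beta(x_n+y_u)$ replaced by $e^{-\frac\beta2A(N-x_n-y_u)}$.*

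Thus the filling is asymptotically a discrete Gaussian vector. If $y_u=0$, the linear statistic is asymptotically Gaussian and independent of the filling. Every $u$ is the sum of such a function and a locally constant one.

#### Fekete points

Let $\Delta_n(E)=\max_{E^n}\prod_{a\ne b}|z_a-z_b|$ be the discriminant of $E$, and put
$$\bar\Delta_n(E)=\frac{\Delta_n(E)}{\operatorname{cap}(E)^{n^2}e^{-nH}(2\pi n)^n}.$$

**Theorem 1.4.** *For an exterior system $E$,*
$$\log\frac{\bar\Delta_n(E)}{\bar\Delta_n(I)^q}=\frac18J^F(E)-\min_{N\in\mathbb Z^p,\ \sum N_j=n}A\big(N-n\omega-\tfrac12s\big)+o(1).$$

#### Shielded components

Now let $E$ be arbitrary. The definitions of $A$ and $\Theta_\beta$ still make sense. The *depth* of a component is the number of closed curves of $E$ that surround it. Let $E_0$ be the union of the components of depth $0$, and let $E'=E\smallsetminus E_0$. The equilibrium measure $\nu_0=\nu$ gives no mass to $E'$.

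For $\ell\ge1$, let $\Phi_\ell$ be the bounded harmonic extension of the function that equals $1$ on the components of depth at least $\ell$ and $0$ on the others. Put $\nu_\ell=-\Delta\Phi_\ell/2\pi$. This measure has mass zero and potential $\Phi_\ell$. If $\beta<2$, define positive numbers $n_\ell$ and a measure $\mu_n$ by
$$n_0=n,\qquad n_\ell=\Big(\frac1\beta-\frac12\Big)\log\frac{n_{\ell-1}}{n_\ell},\qquad \mu_n=\sum_{\ell\ge0}n_\ell\nu_\ell. \tag{1.5}$$
The sum is finite. For $\ell\ge1$, the number $n_\ell$ is asymptotic to $(1/\beta-1/2)$ times the $\ell$-fold iterated logarithm of $n$.

**Theorem 1.5.** *Suppose that $E'$ is not empty.*

1. *If $\beta>2$, then $Z_n^\beta(E)/Z_n^\beta(E_0)=1+O(n^{1-\beta/2})$.*
2. *If $\beta=2$, then $Z_n^2(E)/Z_n^2(E_0)\to\det(1+\mathcal S)_{L^2(E',|dz|)}$. Here $\mathcal S(y,y')$ is the Szegő kernel of the interior of the curve of $E_0$ that surrounds both $y$ and $y'$, and it is zero if there is no such curve.*
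3. *If $\beta<2$, put $m_j=\mu_n(\gamma_j)$. There are $C>0$ and $y\in\mathbb R^p$, depending only on $E$ and $\beta$, such that*
$$Z_n^\beta(E)=C\,b_\beta^n\prod_{\text{arcs}}m_j^{(Q^2-1)/4}\exp\Big(-\frac\beta2\mathcal I[\mu_n]+\Big(\frac\beta2-1\Big)\int\log\frac{d\mu_n}{|dz|}\,d\mu_n\Big)\big(\Theta_\beta(m+y)+o(1)\big).$$
*The filling $N$ has probability $e^{-\frac\beta2A(N-m-y)}/\Theta_\beta(m+y)+o(1)$. In particular, a component $\gamma_j$ of depth $\ell$ carries $(\nu_\ell(\gamma_j)+o(1))\,n_\ell$ particles with probability tending to one.*

The constants $C$ and $y$ are given by Proposition 6.1.

### 1.2 The block Grunsky operator

Parametrize each component of an exterior system by its share of $\nu$. On each component, subtract from $\log|z-w|$ the corresponding kernel of $\mathbb T$ or $I$. The Fourier coefficients of the difference define the *block Grunsky operator* $B$; see Section 2.2. For one arc it is the arc-Grunsky operator of [CJV].

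**Theorem 1.6.** *For an exterior system, $B$ is trace class, $1+B$ is strictly positive, and*
$$-\log\det(1+B)=\frac1{12}J^A(E)+\frac12\sum_{\text{arcs}}\log\omega_j.$$

### 1.3 Example: two circles

Let $E$ consist of two mutually exterior circles. A Möbius map takes them to concentric circles of radii $r<1$ and $1$. There $G$ splits into $2\times2$ blocks with off-diagonal entries $r^m$, two for each $m\ge1$, and $A(k,-k)=k^2\log(1/r)$. The Loewner energies vanish, so Theorem 1.1 reads
$$\frac{Z_n^2(E)}{(2\pi)^n\operatorname{cap}(E)^{n^2}}=\prod_{m\ge1}\frac1{1-r^{2m}}\sum_{N\in\mathbb Z}r^{(N-n\omega_1)^2}+o(1).$$
The Loewner energies also vanish when $E$ is a union of arcs of $\mathbb T$. Theorems 1.1 and 1.3 then give a strong Szegő theorem, with its constant, for Toeplitz determinants whose symbol is supported on several arcs. The case of one arc is due to Widom [W71].

### 1.4 Discussion

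For a single arc with endpoints $\pm1$, the quantities $J^A$, $J^F$ and $M$ reduce to those of [CJV]. Theorem 1.2 is proved there for analytic arcs, and Theorem 1.3 for $C^{19+\alpha}$ arcs and $C^{4+\alpha}$ test functions. For one closed curve, Theorem 1.2 was predicted in [WZ] and proved in [CJ] for $C^{12+\alpha}$ curves; an external potential is added in [JW]. For one analytic closed curve, Theorem 1.4 is Pommerenke's theorem [Pom], in the form given in [JV].

Theta functions are familiar from multi-cut ensembles on the real line [BDE, S13, BG, CFWW], and from real mean field models with analytic interactions [BGK]. For systems of closed curves, Fredholm determinants go back to Schiffer [Sch], and Luo [Luo] has related them to a Loewner energy of multiply connected domains. Part 2 of Theorem 1.5 resembles the outposts found in radial two-dimensional models [ACC].

Several ideas below are borrowed. The equilibrium parametrization comes from [CJV]. The comparison with a product of solvable models follows Shcherbina [S13, S14]. Lemma 5.1 adapts the moment argument of Bourgade, Mody and Pain [BMP], and Lemma 5.2 uses Johansson's loop equation method [J98]. We also use the known determinant identities for one component, which are stated in Section 4.

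The main step is to write the interaction as an absolutely convergent superposition of products of localized statistics. Each of these has Gaussian tails, uniformly in the scale, the temperature and the number of particles. This controls all fillings at once, requires only $C^{2+\alpha}$ smoothness, and survives the limit $\beta\to\infty$.

We do not determine the optimal regularity at a fixed $\beta$. For one closed curve and $\beta=2$ it is the Weil–Petersson class [J22].

## 2. Preliminaries

### 2.1 Regular measures

We identify $\mathbb T$ with $\mathbb R/2\pi\mathbb Z$. The opened curve $\eta$ of an arc $\gamma$ is a Jordan curve around $0$, invariant under $w\mapsto1/w$. The map $\mathcal J$ takes its exterior conformally onto the complement of $\gamma$. By [W69, Lemma 11.1], $\eta$ is $C^{2+\alpha}$.

A parametrization $z:\mathbb T\to\gamma$ of a closed curve is *admissible* if it is injective, positively oriented and $C^{2+\alpha}$, with $z'\neq0$. For an arc, an admissible parametrization is a map $z=\mathcal J\circ w$, where $w$ is an admissible parametrization of $\eta$ with
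$$w(0)=1,\qquad w(-\theta)=1/w(\theta).$$
Such a $z$ is even, and it is injective on $[0,\pi]$. A measure on $\gamma$ is *regular* if it is a positive multiple of the image of $d\theta/2\pi$ under an admissible parametrization.

**Lemma 2.1.** *The restriction of $\nu_\ell$ to a component of depth $\ell$ is regular. For $\ell\ge1$, the rest of $\nu_\ell$ lives on the closed curves of depth $\ell-1$, and it has a $C^{1+\alpha}$ density there.*

*Proof.* For $\ell=0$, let $g$ be the Green function with pole at infinity, extended by zero. For $\ell\ge1$, let $g=1-\Phi_\ell$. Then $\nu_\ell=\Delta g/2\pi$ on $\mathbb C$. Let $\gamma$ have depth $\ell$. The function $g$ vanishes on and inside $\gamma$, and it is positive and harmonic just outside.

If $\gamma$ is closed, Kellogg's theorem and Hopf's lemma show that the normal derivative of $g$ is positive and $C^{1+\alpha}$. Parametrizing by mass gives an admissible parametrization.

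If $\gamma$ is an arc, apply the same argument to $g\circ\mathcal J$ outside $\eta$. It shows that $\nu_\ell|_\gamma$ is the image under $\mathcal J$ of a measure on $\eta$ with positive $C^{1+\alpha}$ density. Average this measure with its image under $w\mapsto1/w$, and parametrize $\eta$ by the resulting mass, starting at $1$. The inversion reverses the orientation of $\eta$ and fixes $1$, so $w(-\theta)=1/w(\theta)$.

Finally, $\Phi_\ell$ is locally constant off $E$, except between a curve of depth $\ell-1$ and the components of depth $\ell$ inside it. Kellogg's theorem gives the last assertion. ∎

### 2.2 Coordinates

From here on $E$ need not be exterior, unless we say so. Fix an admissible parametrization of each component, and let $\lambda_j$ be the image of $d\theta/2\pi$ on $\gamma_j$. We regard functions and measures on $\gamma_j$ as objects on $\mathbb T$. On an arc they are even, so a point mass is split equally between $\theta$ and $-\theta$.

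Put $r_j(\theta)=e^{i\theta}$ if $\gamma_j$ is closed, and $r_j(\theta)=2\cos\theta$ if it is an arc. Then
$$-\log|r_j(\theta)-r_j(\varphi)|=\sum_le_l(\theta)e_l(\varphi). \tag{2.1}$$
For a closed curve the $e_l$ are $m^{-1/2}\cos m\theta$ and $m^{-1/2}\sin m\theta$. For an arc they are $(2/m)^{1/2}\cos m\theta$. In both cases $m\ge1$. We extend each $e_l$ by zero to the other components.

Define the *Grunsky kernel* by
$$L(x,y)=\begin{cases}\log|z(x)-z(y)|-\log|r_j(x)-r_j(y)|,&x,y\text{ both on }\gamma_j,\\ \log|z(x)-z(y)|,&\text{otherwise.}\end{cases}$$
A signed measure $\sigma$ of total mass zero has the coordinates
$$k_j=\sigma(\gamma_j),\qquad \xi_l=\int e_l\,d\sigma.$$
We write $\sigma=\sum k_j\lambda_j+Y$, and we let $\xi^K$ be the part of $\xi$ with frequencies $m\le K$. If $\sigma$ has bounded density in $\theta$, then (2.1) gives
$$\mathcal I[\sigma]=|\xi|^2-\iint L\,d\sigma\,d\sigma. \tag{2.2}$$
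The block Grunsky operator on $\ell^2$ is defined by
$$\langle\xi,B\xi\rangle=-\iint L\,dY\,dY.$$

Let $\mathbf f$ be the vector with entry $(2/m)^{1/2}$ at each even frequency $m$ on each arc, and with all other entries zero. It is the vector $\xi$ of the measure $\frac12\sum_a\delta_a$, and it is not in $\ell^2$ if $q\ge1$. Put $\chi=-\log|2\sin\theta|$ on the arcs and $\chi=0$ on the closed curves. Then $\int\chi\,d\lambda_j=0$.

### 2.3 The reference models

The integrals of Dyson and Selberg [FW] give, with $g=\beta/2$,
$$Z_N^\beta(\mathbb T)=\frac{(2\pi)^N\Gamma(1+gN)}{N!\,\Gamma(1+g)^N},$$
$$\frac{Z_{N+1}^\beta(I)}{Z_N^\beta(I)}=\frac{4^{2gN+1}\,\Gamma(1+gN)^2\,\Gamma(1+gN+g)\,\Gamma(2+gN-g)}{(N+1)\,\Gamma(1+g)\,\Gamma(2+2gN-g)\,\Gamma(2+2gN)}.$$
Both sets have capacity one, and their entropies are $\log2\pi$ and $\log\pi$. Stirling's formula gives
$$\frac{\bar Z_{N+1}^\beta(I)}{\bar Z_N^\beta(I)}=1+\frac{Q^2-1}{4N}+O(N^{-2}).$$
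Hence, for some $C_\beta>0$,
$$\bar Z_N^\beta(\mathbb T)\to\sqrt{\beta/2},\qquad \bar Z_N^\beta(I)\sim C_\beta N^{(Q^2-1)/4}. \tag{2.3}$$
One has $C_2=2^{1/12}e^{3\zeta'(-1)}$; see [CJV, Theorem 1.1]. At zero temperature [Bra],
$$\bar\Delta_N(\mathbb T)=1,\qquad \bar\Delta_N(I)\sim C_\infty N^{1/4}. \tag{2.4}$$

## 3. Basic properties of the block Grunsky operator

### 3.1 Decomposition of the kernel

For a function $f$ of $\theta$ on the components, let $\|f\|$ be its $C^{1+\alpha}$ norm. For a symmetric kernel, put
$$\|L\|=\|L\|_{C^{1+\alpha}}+\|L_{\theta\varphi}\|_{L^1}+\sup_{h\in\mathbb R^2\smallsetminus\{0\}}|h|^{-\alpha/2}\|L_{\theta\varphi}(\cdot+h)-L_{\theta\varphi}\|_{L^1}.$$
The Fejér means $L_K$ and $f_K$, of order $K$ in each variable, converge uniformly and do not increase these norms.

**Lemma 3.1.** *The Grunsky kernel satisfies $\|L\|<\infty$. Suppose that a sequence of admissible parametrizations is bounded in $C^{2+\alpha}$ and converges in $C^1$ to an admissible one; for arcs this refers to $w$. Then the kernels are bounded in norm and converge uniformly.*

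*Proof.* Away from the diagonal, $\log|z(x)-z(y)|$ is $C^{2+\alpha}$. Let $w$ parametrize a closed curve, with Grunsky kernel $L_w$. Near the diagonal, $L_w$ differs by a smooth function from $\log|D|$, where
$$D(\theta,\varphi)=\frac{w(\theta)-w(\varphi)}{\theta-\varphi}=\int_0^1w'(\varphi+t(\theta-\varphi))\,dt.$$
This function is symmetric, $C^{1+\alpha}$ and non-zero, and it satisfies $D_{\theta\varphi}=(D_\theta-D_\varphi)/(\theta-\varphi)$. So the mixed derivative of $L_w$ is a $C^\alpha$ function vanishing on the diagonal, divided by $\theta-\varphi$.

It follows that the mixed derivative is $O(|\theta-\varphi|^{\alpha-1})$. Its increment under a shift by $h$ is $O(|h|^\alpha/|\theta-\varphi|)$ where $|\theta-\varphi|>4|h|$. For small $h$, its $L^1$ modulus of continuity is therefore $O(|h|^\alpha\log(1/|h|))$, and so $\|L_w\|<\infty$.

For an arc, use $w+w^{-1}-\tilde w-\tilde w^{-1}=(w-\tilde w)(w-\tilde w^{-1})/w$. This gives
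$$L(\theta,\varphi)=L_w(\theta,\varphi)+L_w(\theta,-\varphi)-\log|w(\theta)|+\log\tfrac14|a^+-a^-|,$$
and the claim follows from the closed case. All these bounds are uniform along a sequence as in the statement. ∎

For $t>0$ and $x\in\mathbb T$, put
$$S_j(t,x)=t\sum_{m\ge1}e^{-mt+imx}\int_{\gamma_j}e^{-im\theta}\,d\sigma.$$
This is a linear function of $\xi$, and $|S_j|\le|\xi|$ by the Cauchy–Schwarz inequality. By an *average* we mean a function of $\sigma$ of the form
$$\Xi=\int|S_j(t,x)|^2\,d\pi(j,t,x),$$
where $\pi$ is a probability measure that does not depend on $\sigma$.

**Lemma 3.2.** *Let $L$ be a symmetric kernel and $f$ a function, with $\|L\|,\|f\|\le R$. There are a number $\delta$ and an average $\Xi$ such that, for all $\sigma$ of mass zero,*
$$\Big|\iint L\,d\sigma\,d\sigma\Big|+\Big|\int f\,d\sigma\Big|^2\le\delta\,(|k|^2+\Xi), \tag{3.1}$$
*and the operator $B$ attached to $L$ has trace norm at most $\delta$. The number $\delta$ is bounded in terms of $R$. For fixed $R$, it can be taken arbitrarily small if $\sup|L|+\sup|f|$ is small enough.*

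*Proof.* On one component, define
$$W_tf(x)=8t^2\sum_{m\ge1}m^3e^{-mt+imx}\hat f(m).$$
We regard $W_tf$ and $S$ as taking values in $\mathbb R^2$. Since $\int_0^\infty8t^2m^3e^{-2mt}dt=2$, trigonometric polynomials satisfy
$$\int f\,dY=\int_0^\infty\!\!\int_{\mathbb T}W_tf(x)\cdot S(t,x)\,\frac{dx\,dt}{2\pi t}. \tag{3.2}$$
Applying this in each variable gives the corresponding formula for $\iint L\,dY\,dY$.

We have $W_tf=\Psi_t*f'$, where $\Psi_t$ has mean zero. Summing the series gives $|\Psi_t(x)|\le Ct^2(t+|x|)^{-3}$ for $t\le1$ and $|x|\le\pi$, and $|\Psi_t|\le Ct^2e^{-t}$ for $t\ge1$. With $\epsilon(t)=\min(t^{\alpha/4},t^{-1})$, it follows that
$$\|W_tf\|_{L^1}\le C\|f\|\,\epsilon(t),\qquad \|(W_t\otimes W_{t'})L\|_{L^1}\le C\|L\|\,\epsilon(t)\epsilon(t').$$
For the second bound with $t,t'\le1$, use the cancellation of the kernel at the smaller scale, together with $\min(t,t')^{\alpha/2}\le(tt')^{\alpha/4}$.

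The function $\epsilon$ is integrable against $dt/t$. So the coefficient functions $W_tf$ and $(W_t\otimes W_{t'})L$ have finite total mass, bounded in terms of $R$. For fixed $t,t'$ they are also bounded by constants times $\sup|f|$ and $\sup|L|$. By dominated convergence, their total masses are small when these suprema are small. Since $S$ is bounded for each finite measure $Y$, Fejér approximation extends (3.2) to $f$ and $L$.

The inequality $2|S||S'|\le|S|^2+|S'|^2$ and the Cauchy–Schwarz inequality now give (3.1) when $k=0$. The terms involving $k$ are treated in the same way, using the functions $\int L(\cdot,y)\,d\lambda_j(y)$. Finally, the formula for $L$ writes $B$ as an integral of rank one operators of norm at most one, against the coefficient function. This bounds the trace norm. ∎

### 3.2 The Grunsky inequality and the Dirichlet energy

Let $\mathcal H$ be the Hilbert space of pairs $\sigma=(k,\xi)$ with $\sum k_j=0$ and $\xi\in\ell^2$. By Lemma 3.2, the right side of (2.2) defines a bounded operator $\mathcal M$ on $\mathcal H$, and $\mathcal M-1$ is compact. Its compression to $\{k=0\}$ is $1+B$. A function $f$ with $\|f\|<\infty$ defines a vector in $\mathcal H$, through $\sigma\mapsto\int f\,d\sigma$.

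**Proposition 3.3.** *There is $c_0>0$ such that $\mathcal M\ge c_0$. If $\|f\|,\|g\|<\infty$, then*
$$\mathcal D(f,g)=2\langle f,\mathcal M^{-1}g\rangle. \tag{3.3}$$
*Moreover, $\min_\xi\langle(k,\xi),\mathcal M(k,\xi)\rangle=A(k)$.*

*Proof.* Let $\sigma$ have trigonometric polynomial densities. Green's formula gives $\mathcal I[\sigma]=\frac1{2\pi}\int|\nabla U^\sigma|^2$. It also gives $\int F\,d\sigma=\frac1{2\pi}\int\nabla F\cdot\nabla U^\sigma$ for every compactly supported Lipschitz function $F$ on $\mathbb C$.

Since $L$ is bounded, each $e_l$ and each $h_j$ is a Lipschitz function on $E$, so it extends to such an $F$. Each coordinate of $\sigma$ is therefore bounded by a multiple of $\langle\sigma,\mathcal M\sigma\rangle^{1/2}$. By continuity this holds on all of $\mathcal H$. Thus $\mathcal M$ is non-negative and injective. As $\mathcal M-1$ is compact, it has a positive lower bound.

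For $f=U^\sigma|_E$ with $\sigma$ as above, the vector of $f$ is $\mathcal M\sigma$, and the bounded harmonic extension of $f$ is $U^\sigma$. So $\mathcal D(f)=2\mathcal I[\sigma]=2\langle f,\mathcal M^{-1}f\rangle$. These vectors are dense in $\mathcal H$.

The norm of $f$ in $\mathcal H$ is equivalent to its $H^{1/2}$ norm modulo a common constant. Flatten each $\gamma_j$ or $\eta_j$ by a bi-Lipschitz map, and extend $f$ to a neighbourhood. Dirichlet's principle then shows that $\mathcal D(f)$ is bounded by a constant times the square of this norm. Hence (3.3) follows by density and polarization.

Finally, $k_j=\langle h_j,\sigma\rangle$. The constrained minimum is therefore given by the inverse of the matrix $(\langle h_i,\mathcal M^{-1}h_j\rangle)_{i,j<p}$. By (3.3), this matrix is $P$. ∎

## 4. Change of parametrization and proof of Theorem 1.6

We use two known identities.

**(a)** If a $C^{2+\alpha}$ Jordan curve $\gamma$ is parametrized by its exterior conformal map, then $-\log\det(1+B)=I^L(\gamma)/12$. Indeed, $B$ is then the real form of the classical Grunsky operator $\mathsf B$, and $\det(1+B)=\det(1-\mathsf B\mathsf B^*)$ [J22, CJ]. The latter equals $e^{-I^L/12}$ [TT, Wan].

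**(b)** Let an analytic arc with endpoints $\pm1$ be parametrized as $z_e(\cos\theta)$ by its own equilibrium measure. Let $h$ map the exterior of $\eta$ conformally onto $\mathbb D^*$, fixing $\infty$. Then, by [CJV, Theorem 1.6 and Lemma 5.3],
$$-\log\det(1+B)=\tfrac1{24}I^L(\eta)-\tfrac14\log|h'(1)h'(-1)|,\qquad |z_e'(\pm1)|=|h'(\pm1)|^{-2}.$$

The diagonal blocks of our operator use the equilibrium measure of the whole system, so we need these identities for other parametrizations.

**Lemma 4.1.** *Let $z$ be any admissible parametrization of one component $\gamma$, and let $B[z]$ be its operator. Then*
$$-\log\det(1+B[z])=\begin{cases}\frac1{12}I^L(\gamma),&\gamma\text{ closed},\\[2pt] \frac1{24}I^L(\eta)+\frac14\log|w'(0)w'(\pi)|,&\gamma\text{ an arc}.\end{cases}$$

*Proof.* Let $\psi$ be an orientation preserving $C^{2+\alpha}$ diffeomorphism of $\mathbb T$. In the case of an arc, assume that it is odd and fixes $0$. Let $C_\psi$ be the push-forward of measures by $\psi$, written in the coordinates $\xi$. By (2.2),
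$$1+B[z\circ\psi]=C_\psi^t(1+B[z])C_\psi.$$
Taking for $z$ the reference parametrization $r$ shows that $C_\psi$ is bounded and that $C_\psi^tC_\psi-1$ is trace class. Its inverse is $C_{\psi^{-1}}$. Put $\mathcal R(\psi)=\det(C_\psi^tC_\psi)$. Then
$$\det(1+B[z\circ\psi])=\mathcal R(\psi)\det(1+C_\psi^{-1}B[z]C_\psi)=\mathcal R(\psi)\det(1+B[z]). \tag{4.1}$$
In particular, $\mathcal R$ is multiplicative under composition.

We differentiate $\log\mathcal R$ at the identity, in the direction of a smooth vector field $V$. Put
$$\mathcal K_V(\theta,\varphi)=\tfrac12(V(\theta)-V(\varphi))\cot\tfrac{\theta-\varphi}2.$$
The derivative of the Grunsky kernel is $\mathcal K_V(\theta,\varphi)$ for the circle, and $\mathcal K_V(\theta,\varphi)+\mathcal K_V(\theta,-\varphi)$ for the interval. For $V=\sin m\theta$,
$$\mathcal K_V=\tfrac12(\cos m\theta+\cos m\varphi)+\sum_{j=1}^{m-1}\cos(j\theta+(m-j)\varphi). \tag{4.2}$$
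Only a term with $2j=m$ can contribute to the trace of the derivative of $B$. On the circle its cosine and sine parts cancel, and the same holds for $V=\cos m\theta$ by rotation. On the interval the trace is $-m/2$ for even $m$ and $0$ for odd $m$. In both parities this equals $-\frac14(V'(0)+V'(\pi))$.

For smooth $\psi$, integrate along the path $(1-t)\,\mathrm{id}+t\psi$, using multiplicativity. We obtain
$$\mathcal R(\psi)=1\ \text{ on the circle},\qquad \mathcal R(\psi)=(\psi'(0)\psi'(\pi))^{-1/4}\ \text{ on the interval}.$$
Mollification and Lemmas 3.1 and 3.2 extend this to $C^{2+\alpha}$ diffeomorphisms. Together with (4.1) and (a), it proves the closed case.

For an arc we may assume that the endpoints are $\pm1$. From $z-1=(w-1)^2/2w$ we see that $|z_e'(1)|=|w'(0)|^2$, and similarly at $-1$. Hence (b) and (4.1) prove the lemma for analytic arcs.

In general, write $w=\exp(i\theta+g)$ with $g$ odd and periodic, and replace $g$ by its Fejér means. The resulting maps $w_K$ are bounded in $C^{2+\alpha}$ and converge to $w$ in $C^1$. For large $K$ they are admissible, and they define analytic arcs. By Lemmas 3.1 and 3.2, the operators of these arcs and of their opened curves converge in trace norm. The closed case then shows that the Loewner energies converge, so we can pass to the limit. ∎

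*Proof of Theorem 1.6.* The first two assertions follow from Section 3. Let $B_j$ be the diagonal blocks of $B$. In the coordinates $\xi$, the space $\mathcal H_j$ has the inner product $1+B_j$, and $G=\operatorname{diag}(1+B_j)^{-1}(1+B)$. So $G$ is strictly positive, $G-1$ is trace class with trace zero, and
$$\det(1+B)=\det G\,\prod_j\det(1+B_j).$$
On an arc $\gamma_j$, the parameter interval $[0,\theta]$ has $\nu$-mass $\omega_j\theta/\pi$. Also $|z-a_j^+|\sim\frac14|a_j^+-a_j^-||w'(0)|^2\theta^2$. For $a=a_j^+$ this gives
$$|w'(0)|=\frac{\omega_j}{\pi|a_j^+-a_j^-|^{1/2}c_a},\qquad \lim_{z\to a}(\log\rho-\chi)=\log\frac{4\pi c_a^2}{\omega_j}. \tag{4.3}$$
The same holds at $a_j^-$ with $w'(\pi)$. Now apply Lemma 4.1 and compare with (1.3). ∎

## 5. Estimates for the reference models

In this section $\mathbb E$ refers to the gas with $N\ge1$ particles on $\mathbb T$ or on $I$. We put $\iota=1$ for $\mathbb T$ and $\iota=2$ for $I$. Let $X=\sum\delta_{\theta_b}$, symmetrized in the case of $I$. The quantities $\xi$ and $S$ are those of $Y=X-N\lambda$. We fix $\beta_0>0$. *All constants are uniform in $N$ and in $\beta\ge\beta_0$.*

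Let $V$ be a smooth complex vector field, odd in the case of $I$, and put $\nabla_V=\sum V(\theta_b)\partial_{\theta_b}$. For smooth $\Phi$, integration by parts gives the loop equation
$$\mathbb E[\mathcal A_V\Phi]=-\mathbb E[\nabla_V\Phi], \tag{5.1}$$
where
$$\mathcal A_V=\frac{\iota\beta}2\iint\mathcal K_V\,dX\,dX+\Big(1-\frac\beta2\Big)\int\big(V'+(\iota-1)V\cot\theta\big)\,dX.$$

### 5.1 Gaussian tails at every scale

**Lemma 5.1.** *There are $c,C>0$ such that $\mathbb E\,e^{c\beta|S(t,x)|^2}\le e^{C\beta}$ for all $t$ and $x$.*

*Proof.* For $|\zeta|<1$, put
$$\epsilon=1-|\zeta|,\qquad g_\zeta(\theta)=\frac{e^{i\theta}+\zeta}{e^{i\theta}-\zeta},\qquad F=\int g_\zeta\,dX,\qquad T=F^2-N^2.$$
Then $\operatorname{Re}F>0$, and $S(t,x)=t(F-N)/2$ for $\zeta=e^{-t+ix}$.

A direct computation gives $2\mathcal K_{ig_\zeta}(\theta,\varphi)=g_\zeta(\theta)g_\zeta(\varphi)-1$. Take $V=ig_\zeta$ on the circle, and take the odd part of $ig_\zeta$ on the interval. The even part does not contribute to the double integral when $X$ is symmetric. In both cases, therefore, $\iint\mathcal K_V\,dX\,dX=T/2$.

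We have $|g_\zeta|\le2/\epsilon$ and $|g_\zeta'|\le2\operatorname{Re}g_\zeta/\epsilon$. On the interval, also
$$|V\cot\theta|\le\frac2{|e^{i\theta}-\zeta||e^{-i\theta}-\zeta|}\le\frac{\operatorname{Re}g_\zeta(\theta)+\operatorname{Re}g_\zeta(-\theta)}\epsilon.$$
It follows that
$$\Big|\mathcal A_V-\frac{\iota\beta}4T\Big|\le\frac{C\beta|F|}\epsilon,\qquad |\nabla_VT|+|\nabla_V\overline T|\le\frac{C|F|^2}{\epsilon^2}.$$

Let $\kappa\ge1$ be an integer, and write $\|\cdot\|_{2\kappa}$ for the norm in $L^{2\kappa}(\mathbb E)$. Apply (5.1) with $\Phi=T^{\kappa-1}\overline T^\kappa$. Hölder's inequality gives
$$\|T\|_{2\kappa}^2\le\frac C\epsilon\|F\|_{2\kappa}\|T\|_{2\kappa}+\frac{C\kappa}{\beta\epsilon^2}\|F\|_{2\kappa}^2.$$
Hence $\|T\|_{2\kappa}\le D\|F\|_{2\kappa}$, with $D=C(1+\sqrt{\kappa/\beta})/\epsilon$. Since $\|F\|_{2\kappa}^2\le N^2+\|T\|_{2\kappa}$, we get
$$\|T\|_{2\kappa}\le2DN+D^2.$$

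Because $\operatorname{Re}F>0$, we have $|F+N|\ge\max(N,|F-N|)$. Thus $|F-N|\le\min(|T|/N,|T|^{1/2})$. Use the first bound if $D\le N$ and the second if $D>N$. In both cases $\|F-N\|_{2\kappa}\le3D$. This proves
$$\|S(t,x)\|_{2\kappa}\le C(1+\sqrt{\kappa/\beta})$$
for $t\le1$. For $t>1$ the same bound follows from Cauchy's formula for $(F-N)/\zeta$ on the circle $|\zeta|=e^{-1/2}$.

Finally, expand the exponential and use $(\beta+\kappa)^\kappa/\kappa!\le e^{\beta+\kappa}$. ∎

By Jensen's inequality, every average satisfies
$$\mathbb E\,e^{c\beta\Xi}\le e^{C\beta}, \tag{5.2}$$
with the same constants. This remains true for a product of reference models.

### 5.2 Finitely many modes

**Lemma 5.2.** *Fix $K$ and $\delta\in(0,1)$. There is $C=C(K,\delta,\beta_0)$ such that, for every vector $\mathbf t$ with frequencies at most $K$,*
$$\Big|\frac1\beta\log\mathbb E\,e^{\beta\langle\mathbf t,\xi\rangle}-\frac{|\mathbf t|^2}2-\vartheta\langle\mathbf t,\mathbf f\rangle\Big|\le\frac{C(1+|\mathbf t|)^3}N, \tag{5.3}$$
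*and*
$$\mathbb E\,e^{(1-\delta)\frac\beta2|\xi^K|^2}\le e^{C\beta}. \tag{5.4}$$

*Proof.* Let $|\mathbf t|=1$ and $s\ge0$. Put $\mathcal L(s)=\log\mathbb E\,e^{\beta s\langle\mathbf t,\xi\rangle}$, and let $\mathbb E_s$ be the corresponding tilted expectation.

Apply Lemma 3.2 to the kernel $\sum e_l\otimes e_l$, summed over the frequencies up to $2K$. With (5.2) this gives $\mathbb E\,e^{c\beta|\xi^{2K}|^2}\le e^{C\beta}$, where $c$ now depends on $K$. In particular $|\mathcal L(s)|\le C\beta(1+s^2)$. The inequalities of Jensen and Cauchy–Schwarz give
$$\exp\big(\tfrac{c\beta}2\mathbb E_s|\xi^{2K}|^2\big)\le\big(\mathbb E\,e^{c\beta|\xi^{2K}|^2}\big)^{1/2}e^{\mathcal L(2s)/2-\mathcal L(s)}.$$
Hence $\mathbb E_s|\xi^{2K}|^2\le C(1+s^2)$.

Let $g=\sum t_le_l$, and let $V$ be its conjugate function. By (4.2), $\int2\mathcal K_V(\theta,\varphi)\,d\lambda(\varphi)=g(\theta)$. Also $\int Vg'\,d\lambda=-\iota/2$, and on the interval $\int V\cot\theta\,d\lambda=\langle\mathbf t,\mathbf f\rangle$. Substituting $X=N\lambda+Y$ gives
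$$\mathcal A_V=\frac{\iota\beta N}2\big(\langle\mathbf t,\xi\rangle-\vartheta\langle\mathbf t,\mathbf f\rangle\big)+\beta\,O(1+|\xi^{2K}|^2),\qquad \nabla_V\langle\mathbf t,\xi\rangle=-\frac{\iota N}2+O(|\xi^{2K}|).$$
The loop equation with $\Phi=e^{\beta s\langle\mathbf t,\xi\rangle}$ now yields
$$\mathcal L'(s)/\beta=s+\vartheta\langle\mathbf t,\mathbf f\rangle+O\big((1+s^2)/N\big).$$
Integration proves (5.3).

For (5.4), we claim that for each $\delta>0$, all unit vectors $\mathbf t$ and all $s\ge0$,
$$\mathbb P(\langle\mathbf t,\xi\rangle\ge s)\le e^{-(1-\delta)\beta s^2/2+C\beta}. \tag{5.5}$$
If $s\le\epsilon N$, with $\epsilon$ small in terms of $K$ and $\delta$, this follows from (5.3) and Chernoff's bound. It is trivial for bounded $N$, since $\xi^K$ is then bounded.

For the remaining range, put $\varrho=1-1/N$. If $|x|=|y|=1$, then $|x-\varrho y|^2\ge\varrho|x-y|^2$. Apply this to each distance on the circle. On the interval, apply it to both factors of
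$$|2\cos\theta-2\cos\varphi|=|e^{i\theta}-e^{i\varphi}|\,|e^{i\theta}-e^{-i\varphi}|.$$
Add the diagonal terms, each of which is $O(\log N)$, and expand in Fourier series. We obtain
$$-\sum_{a\ne b}\log|r(\theta_a)-r(\theta_b)|\ge\varrho^K|\xi^K|^2-CN\log N.$$
By Jensen's inequality and (2.1), the normalizing constant of the gas with respect to $\lambda^N$ is at least $C^{-N}$. Therefore
$$\mathbb P(|\xi^K|\ge s)\le\exp\big(-\tfrac\beta2\varrho^Ks^2+C\beta N\log N\big).$$
This implies (5.5) for $s\ge\epsilon N$ and large $N$.

A finite net of directions turns (5.5) into the same bound for $|\xi^K|$, with $2\delta$ in place of $\delta$. Integrating the tail and renaming $\delta$ proves (5.4). ∎

For fixed $\beta$, (5.3) shows that, as $N\to\infty$, the coordinates $\xi_l$ converge in law to independent Gaussians with means $\vartheta\mathbf f_l$ and variance $1/\beta$.

## 6. Proofs of Theorems 1.1–1.5

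### 6.1 Reduction to independent reference models

We first give an exact formula that covers all the cases. Choose admissible parametrizations and positive numbers $\omega_j$ and $n^{(j)}$. Let $\rho$ be the density of $\sum\omega_j\lambda_j$ with respect to arc length. Let $\mu=\sum m_j\lambda_j$ have total mass $n$, where each $m_j$ is either $n^{(j)}\omega_j$ or $0$. We assume the *balance condition*
$$\beta U^\mu+(1-\beta/2)\log n^{(j)}=\text{the same constant on every }\gamma_j. \tag{6.1}$$
For an exterior system it holds with $\mu=n\nu$ and $n^{(j)}=n$.

Let $H_j$ and $\bar Z_j(N)$ be the entropy and the normalized partition function of the reference set of $\gamma_j$, with $\bar Z_j(0)=1$. The equilibrium density of that set is $e^{\chi-H_j}$, and $|dz|=e^{L(x,x)}|dr_j|$. Hence
$$d:=\log\rho-\chi=\log\omega_j-H_j-L(x,x)$$
satisfies $\|d\|<\infty$.

Split (1.1) according to the filling. Let $\mathbb E^N$ be the expectation for independent reference gases with $N_1,\dots,N_p$ particles, and let $X$ be their counting measure. The term with filling $N$ is the product of the reference partition functions, multiplied by
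$$\mathbb E^N\exp\Big(\frac\beta2\iint L\,dX\,dX+\int\Big(\big(1-\tfrac\beta2\big)L(x,x)+u\Big)dX\Big).$$
Put $\sigma=X-\mu$, so that $k=N-m$. By (2.1), $\int L(\cdot,y)\,d\mu(y)=-U^\mu$. Insert (1.2) for the reference sets. By (6.1), the terms $-\beta U^\mu+(\beta/2-1)\log n^{(j)}$ integrate to zero against $\sigma$. What remains is
$$Z_n^\beta(E)[e^u]=\Lambda_n\sum_NW_N\,\mathbb E^Ne^{\mathcal Q}, \tag{6.2}$$
where
$$\Lambda_n=b_\beta^n\exp\Big(-\frac\beta2\mathcal I[\mu]+\int\Big(\big(\tfrac\beta2-1\big)\log(n^{(j)}\rho)+u\Big)d\mu\Big),$$
$$W_N=\prod_j\bar Z_j(N_j)\Big(\frac{N_j}{n^{(j)}\omega_j}\Big)^{(\beta/2-1)N_j},$$
$$\mathcal Q=\frac\beta2\iint L\,d\sigma\,d\sigma+\int f\,d\sigma,\qquad f=\Big(\frac\beta2-1\Big)d+u.$$

### 6.2 The Gaussian limit

Let $\tau$ be $\frac12\sum_a\delta_a$ minus any combination of the $\lambda_j$ with total mass $q$. It has mass zero, and its vector $\xi$ is $\mathbf f$. Write $L\tau=\int L(\cdot,y)\,d\tau(y)$.

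**Proposition 6.1.** *Fix $\beta>0$ and $R$. Let $L$ be a Grunsky kernel and $f$ a function, with $\|L\|,\|f\|\le R$.*

1. *There are $\epsilon,c,C>0$ with the following property. Suppose that $\|L'\|,\|f'\|\le R$ and $\sup|L'-L|+\sup|f'-f|\le\epsilon$. Then the corresponding exponent $\mathcal Q'$ satisfies, for all $m$ and $N$,*
$$\mathbb E^Ne^{(1+\epsilon)\mathcal Q'}\le Ce^{-c|k|^2}.$$
2. *Suppose that $(L',f')\to(L,f)$ uniformly, with norms at most $R$, and that $\min_j m_j\to\infty$. Then, uniformly for bounded $k$,*
$$\mathbb E^Ne^{\mathcal Q'}=\det(1+B)^{-1/2}\,e^{\,\mathcal C-\frac\beta2A(k-y)}+o(1).$$
*Here, with $f_\tau=f+(\beta/2-1)L\tau$,*
$$\mathcal C=\frac{\mathcal D(f_\tau)}{4\beta}+\vartheta\int f\,d\tau+\frac{\beta\vartheta^2}2\int L\tau\,d\tau,\qquad y_j=\vartheta\tau(\gamma_j)+\frac{\mathcal D(h_j,f_\tau)}{2\beta}.$$

*Proof.* Let $\mathcal Q_K$, $\mathcal M_K$ and $B_K$ be formed from the Fejér means. The exponent $\mathcal Q_K$ depends only on $k$ and $\xi^K$. By Lemma 3.2, $\mathcal M_K\to\mathcal M$ in norm and $B_K\to B$ in trace norm. We may assume that $c_0<1$ in Proposition 3.3. For large $K$ we have $\mathcal M_K\ge c_0/2$, and absorbing the linear term gives
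$$\mathcal Q_K\le\frac\beta2\Big(1-\frac{c_0}4\Big)|\xi^K|^2-\frac{\beta c_0}8|k|^2+C. \tag{6.3}$$
Given $\delta>0$, Lemma 3.2 also shows that, for large $K$ and small $\epsilon$,
$$|\mathcal Q'-\mathcal Q_K|\le\delta(1+|k|^2+\Xi) \tag{6.4}$$
for some average $\Xi$.

Choose a Hölder exponent so close to $1$ that (5.4) applies to the first term of (6.3), on each component. Then choose $\delta$ so small that $\delta|k|^2$ is absorbed by (6.3), and that (5.2) applies to $\delta\Xi$ with the conjugate exponent. This is possible because the constants in (5.2) do not depend on $K$. Fixing $K$ and then $\epsilon$ proves part 1.

Part 1 applies both to $\mathcal Q'$ and to $\mathcal Q_K$ for all large $K$, with the same constants. By (6.4), (5.2) and Hölder's inequality, for bounded $k$,
$$|\mathbb E^Ne^{\mathcal Q'}-\mathbb E^Ne^{\mathcal Q_K}|\le\mathbb E^N\big[|\mathcal Q'-\mathcal Q_K|(e^{\mathcal Q'}+e^{\mathcal Q_K})\big]\le C\delta.$$
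It is therefore enough to find the limit for $\mathcal Q_K$ and then let $K\to\infty$.

For fixed $K$, the variables $e^{\mathcal Q_K}$ are uniformly integrable. By (5.3), we may replace $\sigma$ by $\vartheta\tau+\sigma'$. Here $\sigma'$ has masses $k_j-\vartheta\tau(\gamma_j)$, and its coordinates $\xi'$ are independent centered Gaussians of variance $1/\beta$. Since $\beta\vartheta=\beta/2-1$, the Gaussian integral equals $\det(1+B_K)^{-1/2}$ times the exponential of
$$\vartheta\int f_K\,d\tau+\frac{\beta\vartheta^2}2\int L_K\tau\,d\tau+\max_{\xi'}\Big(-\frac\beta2\langle\sigma',\mathcal M_K\sigma'\rangle+\big\langle f_K+(\tfrac\beta2-1)L_K\tau,\ \sigma'\big\rangle\Big).$$
By Lemma 3.2, each term converges as $K\to\infty$.

In the limit, the maximum over all of $\mathcal H$ is attained at $\beta^{-1}\mathcal M^{-1}f_\tau$. By (3.3) its value is $\mathcal D(f_\tau)/4\beta$, and the maximizer has masses $\mathcal D(h_j,f_\tau)/2\beta$. By the last assertion of Proposition 3.3, prescribing the masses of $\sigma'$ lowers the maximum by $\frac\beta2A(k-y)$. ∎

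We next sum over the fillings. Suppose that $m_j=n^{(j)}\omega_j\to\infty$ for every $j$. Put $w_j(m)=\sqrt{\beta/2}$ for a closed curve, and $w_j(m)=C_\beta m^{(Q^2-1)/4}$ for an arc. Since $\sum k_j=0$,
$$0\le\sum_jN_j\log\frac{N_j}{m_j}\le\sum_j\frac{k_j^2}{m_j}. \tag{6.5}$$
The ratio $(N_j+1)/m_j$ and its inverse are at most $2+|k|$. So, by (2.3), the quotient $W_N/\prod w_j(m_j)$ tends to $1$ uniformly for bounded $k$. For all $k$ it is at most $C(1+|k|)^Ce^{o(1)|k|^2}$. Part 1 of the proposition controls the tails of the sum (6.2), and part 2 gives
$$Z_n^\beta(E)[e^u]=\Lambda_n\prod_jw_j(m_j)\,\det(1+B)^{-1/2}e^{\mathcal C}\big(\Theta_\beta(m+y)+o(1)\big). \tag{6.6}$$
The same holds for each filling separately, uniformly in $N$, with the corresponding term of $\Theta_\beta$.

### 6.3 Proof of Theorems 1.1–1.3

Let $E$ be an exterior system. Parametrize it by $\nu$, which is possible by Lemma 2.1, and take $\mu=n\nu$. Then $\Lambda_n$ is the denominator in (1.2), multiplied by $e^{n\int u\,d\nu}$. By (2.3),
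$$\prod_jw_j(m_j)\sim\bar Z_n^\beta(\mathbb T)^{p-q}\,\bar Z_n^\beta(I)^q\prod_{\text{arcs}}\omega_j^{(Q^2-1)/4}. \tag{6.7}$$
By Theorem 1.6,
$$\det(1+B)^{-1/2}\prod_{\text{arcs}}\omega_j^{-1/4}=e^{J^A(E)/24}. \tag{6.8}$$

Choose $\tau=\frac12\sum_a\delta_a-q\nu$. The definition of $L$ gives
$$L\tau=\frac12\sum_a\log|z-a|-q\log\operatorname{cap}(E)+\chi.$$
Thus $d+L\tau=v-q\log\operatorname{cap}(E)$. In particular $\|v\|<\infty$, and $f_\tau=(\beta/2-1)v+u$ up to a constant. Since $\tau(\gamma_j)=q_j-q\omega_j$, we get $m+y=x_n+y_u$. Since $\beta\vartheta^2=Q^2/2$, we also get
$$\mathcal C=\frac{\mathcal D(u)}{4\beta}+\frac\vartheta2M[u]+\frac{Q^2}8\Big(\mathcal D(v)+2\int(d+v)\,d\tau\Big).$$

It remains to evaluate the last integral. We have $\int d\,d\nu=-H$ and $\int v\,d\nu=-H+q\log\operatorname{cap}(E)$. At an endpoint $a$, the value $d(a)$ is given by (4.3), and
$$v(a)=\log c_a+\frac12\sum_{a'\ne a}\log|a-a'|.$$
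Adding these terms and comparing with (1.4) gives
$$\mathcal D(v)+2\int(d+v)\,d\tau+2\sum_{\text{arcs}}\log\omega_j=J^F(E). \tag{6.9}$$

Substituting (6.7)–(6.9) in (6.6), with $u=0$, proves Theorem 1.2. Dividing (6.6) by the same formula with $u=0$ proves Theorem 1.3. Theorem 1.1 is the case $\beta=2$ of Theorem 1.2. ∎

### 6.4 Proof of Theorem 1.4

For one reference model with $N$ points, put
$$\mathcal E=\log\Delta_N-\sum_{a\ne b}\log|r(\theta_a)-r(\theta_b)|\ge0.$$
If $\Phi$ is a continuous function of the configuration, then $\frac2\beta\log\mathbb E\,e^{\beta\Phi/2}\to\max(\Phi-\mathcal E)$ as $\beta\to\infty$. The estimates of Section 5 are uniform in $\beta\ge1$. With $\xi'=\xi^K-\frac12\mathbf f^K$, they therefore give
$$\Xi\le C(1+\mathcal E),\qquad (1-\delta)|\xi^K|^2\le\mathcal E+C_{K,\delta}, \tag{6.10}$$
$$\max\big(2\langle\mathbf t,\xi'\rangle-\mathcal E\big)=|\mathbf t|^2+O\big((1+|\mathbf t|)^3/N\big). \tag{6.11}$$
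We draw two conclusions as $N\to\infty$.

**(A)** On configurations with bounded $\mathcal E$, we have $\mathcal E\ge|\xi'|^2-o(1)$. Indeed, $\xi'$ is bounded by (6.10), and we can take $\mathbf t=\xi'$ in (6.11).

**(B)** For each $\mathbf t$ there are configurations with $\xi'\to\mathbf t$ and $\mathcal E\to|\mathbf t|^2$. Indeed, the maximizers in (6.11) have bounded $\mathcal E$ by (6.10). By (A), they satisfy $|\xi'-\mathbf t|^2\le o(1)$.

Now let $\mathcal E$ denote the sum over the components. Let $\bar\Delta_j(N)$ be the normalized discriminant of the reference set of $\gamma_j$, with $\bar\Delta_j(0)=1$. The computation of Section 6.1 gives
$$\log\bar\Delta_n(E)=\max_N\Big\{\sum_j\Big(\log\bar\Delta_j(N_j)+N_j\log\frac{N_j}{n\omega_j}\Big)+\max(\mathcal Q^\infty-\mathcal E)\Big\},$$
where $\mathcal Q^\infty=\iint L\,d\sigma\,d\sigma+\int d\,d\sigma$. The bounds (6.3) and (6.4) apply to $\mathcal Q^\infty$, with $\beta/2$ replaced by $1$. Together with (6.10), they give
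$$\mathcal Q^\infty-\mathcal E\le C-c(|k|^2+\mathcal E).$$
By (2.4) and (6.5), the first sum is at most $q\log\bar\Delta_n(I)+C\log(2+|k|)+C|k|^2/n$. For bounded $k$ it equals $q\log\bar\Delta_n(I)+\frac14\sum_{\text{arcs}}\log\omega_j+o(1)$. Comparison with one configuration having bounded $k$ and $\mathcal E=0$ shows that the maximum is attained with $k$ and $\mathcal E$ bounded.

In that range, (6.4) and (6.10) allow us to replace $\mathcal Q^\infty$ by $\mathcal Q_K^\infty$, with an error that tends to zero as $K\to\infty$. By (A) and (B), we may then replace $\mathcal E$ by $|\xi'|^2$ and maximize freely over $\xi'$. This is the quadratic problem of Section 6.2, with $\vartheta=1/2$. As $K\to\infty$, its value tends to
$$\frac18\Big(\mathcal D(v)+2\int(d+v)\,d\tau\Big)-A\big(k-\tfrac12s\big).$$
Now use (6.9) and maximize over the filling. ∎

### 6.5 Proof of Theorem 1.5

*The case $\beta<2$.* Take $\mu=\mu_n$, and take $n^{(j)}=n_\ell$ when $\gamma_j$ has depth $\ell$. On such a component, (1.5) gives
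$$\beta U^{\mu_n}=-\beta n\log\operatorname{cap}(E)+\beta(n_1+\dots+n_\ell)=-\beta n\log\operatorname{cap}(E)+\Big(1-\frac\beta2\Big)\log\frac n{n_\ell}.$$
So the balance condition holds. On the same component,
$$\mu_n/n_\ell=\nu_\ell+(n_{\ell+1}/n_\ell)\,\nu_{\ell+1}.$$
We have $n_\ell\to\infty$ and $n_{\ell+1}/n_\ell\to0$. By Lemma 2.1, this measure is regular for large $n$. On an arc it does not depend on $n$. On a closed curve its density converges in $C^{1+\alpha}$ to that of $\nu_\ell$.

Parametrize by these measures, with fixed starting points. The parametrizations are bounded in $C^{2+\alpha}$ and converge in $C^1$. By Lemma 3.1, the corresponding kernels and functions $f$ satisfy the hypothesis of Proposition 6.1, part 2. Thus (6.6) applies, with $B$, $\mathcal C$ and $y$ formed from the limiting parametrization. This is part 3 of the theorem.

*The case $\beta\ge2$.* Parametrize the components of depth $\ell$ by $\nu_\ell$, and put $\omega_j=\nu_\ell(\gamma_j)$. Take $n^{(j)}=n$ and $\mu=n\nu$, so that $m_j=0$ on $E'$. The potential $U^\nu$ is constant on all of $E$, so (6.1) holds.

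On $E_0$ we have $N_j\log(N_j/m_j)\le k_j+k_j^2/m_j\le C|k|$. On $E'$ we have $N_j=k_j$, and if $N_j\ge1$, then
$$\Big(\frac{N_j}{n\omega_j}\Big)^{(\beta/2-1)N_j}\le C^{N_j}\,n^{1-\beta/2}.$$
By Theorem 1.2, $Z_n^\beta(E_0)$ is comparable to $\Lambda_n\prod_{\gamma_j\subset E_0}w_j(m_j)$. Hence, by Proposition 6.1, part 1, a filling with at least one particle on $E'$ contributes at most
$$Cn^{1-\beta/2}e^{C|k|-c|k|^2}Z_n^\beta(E_0) \tag{6.12}$$
to (6.2). The other fillings add up to $Z_n^\beta(E_0)$. Summing (6.12) proves part 1.

Finally, let $\beta=2$. Separating the particles on $E'$ gives
$$\frac{Z_n^2(E)}{Z_n^2(E_0)}=\sum_{l=0}^n\frac1{l!}\int_{(E')^l}\prod_{a<b}|y_a-y_b|^2\,\frac{Z_{n-l}^2(E_0)[e^{u}]}{Z_n^2(E_0)}\prod_a|dy_a|,\qquad u=2\sum_a\log|\cdot-y_a|.$$
By (6.12), the series converges uniformly in $n$. For fixed $l$, the functions $u$ form a compact family, so the integrand is bounded by Proposition 6.1, part 1. It remains to find its pointwise limit.

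Let $\nu^y$ be the harmonic measure from $y$ on the curve of $E_0$ that surrounds $y$. Put $\sigma=\sum_a(\nu-\nu^{y_a})$. On $E_0$ we have $u=2U^\sigma+2l\log\operatorname{cap}(E)$. Using the Dirichlet form of $E_0$, we find
$$\int u\,d\nu=2l\log\operatorname{cap}(E),\qquad \frac{\mathcal D(u)}8=\mathcal I[\sigma]=l^2\log\operatorname{cap}(E)+\sum_{a,b}U^{\nu^{y_a}}(y_b).$$
Also $(y_u)_j=\sigma(\gamma_j)$. Thus $(n-l)\omega+y_u$ differs from $n\omega$ by an integer vector, and the theta functions cancel. By Theorems 1.1 and 1.3, the integrand converges to
$$(2\pi)^{-l}\prod_{a<b}|y_a-y_b|^2\exp\Big(\sum_{a,b}U^{\nu^{y_a}}(y_b)\Big)=\prod_{a<b}e^{-2g(y_a,y_b)}\prod_a\frac1{2\pi\operatorname{crad}(y_a)}.$$
Here $g$ and $\operatorname{crad}$ are the Green function and the conformal radius of the interiors of the curves of $E_0$, with $g=0$ for points in different interiors.

Map each interior conformally onto the disc. Cauchy's determinant formula identifies the last product with $\det(\mathcal S(y_a,y_b))$. The limit is therefore the Fredholm series of $\det(1+\mathcal S)$, which proves part 2. ∎
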